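\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{rem}{Remark}

\title[Debye's law for diluted spring networks]{Debye's law for randomly diluted spring networks and its dependence on arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the low-frequency asymptotics of the integrated density of states of a rigid periodic network of central-force springs, each of which is deleted independently with small probability.
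If the vertices have algebraic coordinates, as for the triangular and the face-centered cubic lattice, Debye's law holds in every dimension $d\geq2$, with a constant given by the homogenized elasticity tensor and an effective mass.
The arithmetic assumption cannot be dropped: in a one-parameter family of planar triangulations, the law fails at every dilution for an open dense set of parameters, even when the elastic moduli are positive.
We also show that a power law replaces the Lifshitz tail of the scalar theory.
The main tool is a Korn inequality modulo floppy modes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Debye's law \cite{Debye} is the basic description of the slow vibrations of a solid.
It says that the number $N(\lambda)$ of modes per unit volume with squared frequency at most $\lambda$ satisfies
\begin{equation}\label{eq: Debye}
N(\lambda)-N(0)\sim c\,\lambda^{d/2}\qquad\text{as }\lambda\searrow0,
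\end{equation}
where $c$ is determined by the speeds of sound.
For a perfect crystal this is a Fourier computation.
For the scalar Laplacian of bond percolation on $\Z^d$, M\"uller and Stollmann \cite{MuSt} show by heat kernel estimates that $N(\lambda)-N(0)$ is comparable to $\lambda^{d/2}$ in the supercritical phase.
In the subcritical phase Kirsch and M\"uller \cite{KiMu} find a Lifshitz tail $\exp(-\lambda^{-1/2+o(1)})$.

The standard vectorial model of a disordered solid is the diluted network of central-force springs \cite{FeSe,FeThGa}.
Its density of states has been studied numerically and by effective medium theory since \cite{GaTh}, and that theory predicts \eqref{eq: Debye} whenever the elastic moduli are positive.
To our knowledge this prediction has not been proved or disproved at any nontrivial dilution.
Rigorous work on such networks concerns rigid components \cite{Holroyd} and homogenization when the lattice satisfies a Korn inequality \cite{NeVa}.
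For general percolation operators with algebraic entries, a determinant argument bounds $N(\lambda)-N(0)$ by $C/|\log\lambda|$, see \cite{Veselic}.

In this paper we prove the prediction at small dilution for algebraic geometries and disprove it in general.
A \emph{network} consists of a $\Z^d$-periodic set $V\subseteq\R^d$ with $V_0=V\cap[0,1)^d$ finite and nonempty, a periodic set of bonds $b=\{x,y\}\subseteq V$, periodic spring constants $\kappa_b>0$, and periodic positive definite mass matrices $m_x$.
We require that the endpoints of a bond lie in equal or touching cells $z+[0,1)^d$, $z\in\Z^d$.
The strain of a displacement $u:V\to\R^d$ in the bond $b$ is
\[
\eps_b(u)=\langle u_x-u_y,x-y\rangle .
\]
The network is \emph{rigid} if only the rigid motions $x\mapsto Wx+v$, $W^T=-W$, have zero strain in all bonds.
Any finite-range network with period lattice $G\Z^d$ takes this form after enlarging the period and substituting $G^{-1}x$ for $x$ and $G^Tu$ for $u$.
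In particular, all Bravais lattices have rational coordinates.

Let $\omega_b\in\{0,1\}$ be independent with $\Pb(\omega_b=1)=p$, and call $b$ \emph{open} if $\omega_b=1$. We set
\[
\En(u)=\sum_b\omega_b\kappa_b\,\eps_b(u)^2,\qquad \|u\|^2=\sum_{x\in V}\langle m_xu_x,u_x\rangle .
\]
A \emph{floppy mode} is a displacement with $\En(u)=0$.
Let $H$ be the self-adjoint operator of the form $\En$ in the Hilbert space with norm $\|\cdot\|$, and let
\[
N(\lambda)=\Ex\tr\big(\1_{V_0}\1_{[0,\lambda]}(H)\1_{V_0}\big)
\]
be its integrated density of states.
The homogenized elastic energy of a symmetric matrix $F$ is
\begin{equation}\label{eq: A}
\A(F)=\inf_\varphi\ \Ex\sum_{b\in B_0}\omega_b\kappa_b\,\eps_b(F+\varphi)^2 .
\end{equation}
Here $B_0$ contains one bond from each translation class, $F$ also denotes the displacement $x\mapsto Fx$, and $\varphi$ runs over the bounded stationary random displacements.
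The acoustic tensor is the symmetric matrix $A(k)$ with $\langle A(k)v,v\rangle=\A(\frac12(v\otimes k+k\otimes v))$.

\begin{theorem}\label{theorem: Debye}
Let $d\geq2$ and consider a rigid network whose vertices have algebraic coordinates. Then there is $p_0<1$ such that for all $p\in[p_0,1]$ the form $\A$ and the effective mass $\M$, defined in \eqref{eq: M} below, are positive definite, and
\[
\lim_{\lambda\searrow0}\frac{N(\lambda)-N(0)}{\lambda^{d/2}}
=c_D:=\frac1{d(2\pi)^d}\int_{S^{d-1}}\tr\Big(\big(\M^{-1}A(k)\big)^{-d/2}\Big)\,d\mathcal H^{d-1}(k).
\]
\end{theorem}

One might expect this to follow from the positivity of $\A$ alone.
However, the deleted springs may leave behind a chain of levers, which vibrates at a frequency that is exponentially small in its length.
Its probability is only exponentially small as well, so that such chains compete with the sound waves.
Which of the two dominates depends on the arithmetic of $V$.

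To see this, let $\theta\in(0,1)$. We take the square lattice, add the vertices $\Z^2+(\theta,\frac12)$, and join each new vertex to the four corners of its square.
With $\kappa_b=1$ and $m_x=\mathrm{Id}$ this gives a network $\mathcal N_\theta$, which is rigid because it triangulates the plane.

\begin{theorem}\label{theorem: failure}
For the networks $\mathcal N_\theta$ the following hold.
\begin{itemize}
\item[(i)] There is $p_1<1$ such that $\A$ is positive definite for all $p\geq p_1$ and all $\theta$.
\item[(ii)] For all $p\in(0,1)$ and $\gamma>0$ there is an open dense set of $\theta$ for which $N(\lambda)-N(0)\geq\lambda^\gamma$ for all small $\lambda>0$.
\item[(iii)] If $\theta$ is irrational and $\liminf_{s\to\infty}\frac1s\log\dist(s\theta,\Z)=-\infty$ along the integers $s$, then $N(\lambda)-N(0)=\lambda^{o(1)}$ as $\lambda\searrow0$ for every $p\in(0,1)$.
\end{itemize}
\end{theorem}

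The parameters in (iii) form a dense $G_\delta$ set, on which Debye's law fails however few springs are removed.
By (ii), the number $p_0$ in Theorem \ref{theorem: Debye} cannot be chosen uniformly for the algebraic $\theta$ of any interval.
A comparable effect of Liouville parameters on the density of states is known for quasi-periodic operators, see \cite{AvLaShZh}.

Levers are present in the triangular lattice too, where they rule out a Lifshitz tail.

\begin{theorem}\label{theorem: power law}
Consider the triangular lattice and $p\in(0,1)$. There is $\gamma_1<\infty$ such that $N(\lambda)-N(0)\geq\lambda^{\gamma_1}$ for all small $\lambda>0$.
If $p$ is below the critical probability of bond percolation, there is also $\gamma_2>0$ such that $N(\lambda)-N(0)\leq\lambda^{\gamma_2}$ for all small $\lambda>0$.
\end{theorem}

For Theorem \ref{theorem: Debye} we alter a displacement on an exceptional set around the defects and apply the classical Korn inequality to the result.
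This scheme is used for perforated domains in \cite{JiKoOl} and for functions with a small jump set in \cite{CaChSc,GiGl}.
An arbitrary alteration would discard the lever modes that we have to count. We therefore alter the displacement only by a floppy mode.
Let $D_z(u)$ be the squared distance of $u$ from the rigid motions on the $3^d$ cells around $z\in\Z^d$.

\begin{theorem}\label{theorem: approximation}
In the setting of Theorem \ref{theorem: Debye} and for $p$ close to $1$, there are stationary weights $w_z\geq1$ with $\Ex w_0^d<\infty$ such that almost surely every displacement $u$ differs by a floppy mode from a displacement $\tilde u$ with
\[
\sum_{z\in\Z^d}w_z^{-1}D_z(\tilde u)\leq C\,\En(u).
\]
\end{theorem}

After fixing notation, we prove a local version of Theorem \ref{theorem: approximation} in Section \ref{sec: approximation}.
In Section \ref{sec: Debye} we combine it with homogenization and a count of modes in large boxes to obtain Theorem \ref{theorem: Debye}.
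The lever chains behind Theorems \ref{theorem: failure} and \ref{theorem: power law} are constructed in Section \ref{sec: levers}.

\subsection{Notation}

Constants $C,c>0$ may depend on the network and may differ between occurrences.
Elements of $\Z^d$ are called sites. Distances between sites are taken in the maximum norm, two sites are adjacent if their distance is $1$, and connectedness refers to this adjacency.
For $S\subseteq\Z^d$ we let $S^{+r}$ be the set of sites within distance $r$ of $S$, and $V(S)=V\cap(S+[0,1)^d)$. We abbreviate $z^{+r}=\{z\}^{+r}$.
The quantities $\En(u;S)$ and $\|u\|_S^2$ are the parts of $\En(u)$ and $\|u\|^2$ that come from bonds and vertices contained in $V(S)$.
We have
\[
D_z(u)=\min_{\rho\text{ rigid}}\sum_{x\in V(z^{+1})}|u_x-\rho(x)|^2,
\]
and we denote the minimizer by $\rho_z$. It is linear in $u$.
If $z,z'$ are adjacent, then $V(z^{+1})\cap V(z'^{+1})$ affinely spans $\R^d$, and hence
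\begin{equation}\label{eq: neighbors}
|\rho_z(x)-\rho_{z'}(x)|^2\leq C(1+|x-z|)^2\big(D_z(u)+D_{z'}(u)\big)\qquad\text{for all }x\in\R^d .
\end{equation}
The symmetrized gradient of $U:\R^d\to\R^d$ is $e(U)$.

\section{Approximation modulo floppy modes: Proof of Theorem \ref{theorem: approximation}}\label{sec: approximation}

In this section and the next the network is rigid and $d\geq2$.

\subsection{Clusters of defects and holes}

We first localize the rigidity assumption.

\begin{lemma}\label{lemma: local rigidity}
There is $\ell\geq1$ such that $D_z(u)\leq C\sum_{b\subseteq V(z^{+\ell})}\eps_b(u)^2$ for all $z$ and $u$.
\end{lemma}

\begin{proof}
Let $X_r$ be the space of displacements on $V(0^{+r})$ with zero strain in all bonds contained in this set.
For fixed $r$, the restrictions of the spaces $X_{r'}$, $r'\geq r$, form a decreasing sequence of subspaces of $X_r$. It is eventually equal to some $X_r^*$.
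The restriction $X_{r+1}^*\to X_r^*$ is onto. Thus every element of $X_1^*$ extends to a strain-free displacement of $V$, and is a rigid motion.
Choose $\ell$ such that $X_\ell$ restricts to $X_1^*$. Then $D_0$ vanishes on the kernel of the quadratic form on the right-hand side, which gives the claim since the dimension is finite.
\end{proof}

A site $z$ is \emph{good} if all bonds in $V(z^{+\ell})$ are open, and \emph{bad} otherwise. Thus
\begin{equation}\label{eq: good}
D_z(u)\leq C\,\En(u;z^{+\ell})\qquad\text{for good }z .
\end{equation}
A \emph{cluster} is a connected component $K$ of the set of bad sites. We set
\[
t(z)=\sup\{|K|\,:\,K\text{ is a cluster and }\dist(z,K)\leq|K|\},\qquad\sup\emptyset=0 .
\]

\begin{lemma}\label{lemma: Peierls}
For every $\alpha>0$ there is $p(\alpha)<1$ such that for $p\geq p(\alpha)$ all clusters are almost surely finite, $\Ex e^{\alpha t(0)}<\infty$ and $\Pb(t(0)=0)>0$.
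The number $p(\alpha)$ depends only on $\alpha$, $d$, $\ell$ and the number $\beta$ of bonds in $V(0^{+\ell})$.
\end{lemma}

\begin{proof}
Among any $n$ sites there are at least $n/(4\ell+1)^d$ with mutual distances larger than $2\ell$. These are bad independently, each with probability at most $\beta(1-p)$.
A site lies in at most $C(d)^n$ connected sets of size $n$. Hence the probability that some connected set of $n$ bad sites comes within distance $n$ of the origin is at most
\[
(2n+1)^dC(d)^n\big(\beta(1-p)\big)^{n/(4\ell+1)^d}.
\]
All three claims follow for $p$ close to $1$.
\end{proof}

From now on $p\geq p(d)$.
For a cluster $K$, let $\hat K$ be the union of $K$ and the finite components of $\Z^d\setminus K$.
If $K'$ is another cluster, then $K^{+1}$ is connected and disjoint from $K'$. Therefore
\begin{equation}\label{eq: one component}
K^{+1}\text{ lies in a single component of }\Z^d\setminus K' .
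\end{equation}
It follows that $\hat K$ and $\hat K'$ are either nested, or disjoint and not adjacent.
Moreover, $\hat K$ has diameter at most $|K|$, and $t\geq|K|$ on $\hat K\cup K^{+1}$.
So almost surely every site lies in finitely many of the sets $\hat K$. The maximal ones are called \emph{holes}.

The next lemma is well known. We recall the argument of Tim\'ar \cite{Timar}.

\begin{lemma}\label{lemma: boundary}
If $K\subseteq\Z^d$ is connected and $Y$ is a component of $\Z^d\setminus K$, then $Y\cap K^{+1}$ is connected.
\end{lemma}

\begin{proof}
Suppose that $Y\cap K^{+1}$ splits into nonempty, nonadjacent sets $\Gamma_1,\Gamma_2$. Mark the edges of the adjacency graph that join $K$ to $\Gamma_1$.
Every triangle contains an even number of marked edges. Since triangles generate the cycle space, so does every cycle.
But a cycle that passes from $K$ to $\Gamma_1$, through $Y$ to $\Gamma_2$ and back through $K$ contains exactly one.
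\end{proof}

\subsection{The spectral gap of finite subnetworks and the local approximation}

Arithmetic enters only through the following condition.
\begin{itemize}
\item[(G)] There is $a>0$ such that for every subnetwork with $n$ vertices and an arbitrary set of bonds between them, the nonzero eigenvalues of $\sum_b\kappa_b\eps_b(u)^2$ relative to $\|u\|^2$ are at least $e^{-an}$.
\end{itemize}
We verify it by the determinant argument of \cite{Luck,Veselic}.

\begin{lemma}\label{lemma: gap}
If the vertices have algebraic coordinates, then {\rm (G)} holds.
\end{lemma}

\begin{proof}
The coordinates of the bond vectors $x-y$ form a finite set. After multiplication by a fixed integer $j\geq1$ they are algebraic integers in a fixed number field of degree $k$.
Let $R$ be the matrix of $u\mapsto(j\eps_b(u))_b$ for the subnetwork, let $r\leq dn$ be its rank, and let $\Delta\neq0$ be an $r\times r$ minor.
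Each row of $R$ has at most $2d$ nonzero entries, so by Hadamard's inequality every conjugate of $\Delta$ has modulus at most $C^r$.
The product of the $k$ conjugates is a nonzero integer. Hence $|\Delta|\geq C^{-r(k-1)}$.
The product of the nonzero singular values of $R$ is at least $|\Delta|$, and each of them is at most $C$ because the degrees are bounded.
So the smallest one is at least $C^{-kr}$.
Masses and spring constants change the eigenvalues by bounded factors.
\end{proof}

We prove the following local version of Theorem \ref{theorem: approximation}. Its second part needs no arithmetic and will give the positivity of $\A$.

\begin{theorem}\label{theorem: approximation precise}
Let $p\geq p(d)$. For a finite set $S\subseteq\Z^d$ write $S^*=S^{+r}$ with $r=\max_St+\ell+1$. Almost surely the following hold.
\begin{itemize}
\item[(i)] Assume {\rm (G)}. There is a linear map $u\mapsto\tilde u$ such that $u-\tilde u$ is a locally finite sum of floppy modes, each supported in a hole, and for all finite $S$
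\[
\sum_{z\in S}e^{-a_1t(z)}D_z(\tilde u)\leq C\,\En(u;S^*).
\]
Here $a_1\geq1$ depends only on the network.
\item[(ii)] For every $u$ there is $\hat u$ with $\hat u=u$ outside the holes and, for all finite $S$,
\[
\sum_{z\in S}e^{-t(z)}D_z(\hat u)\leq C\,\En(u;S^*).
\]
\end{itemize}
\end{theorem}

Theorem \ref{theorem: approximation} follows from (i) and Lemma \ref{lemma: gap} with $w_z=e^{a_1t(z)}$ and $p\geq p(da_1)$.

\begin{proof}
For a cluster $K$ put $K^\sharp=K^{+(\ell+1)}$. Every site lies in at most $C$ of these sets, and $K^\sharp\subseteq S^*$ whenever $K^{+1}$ meets $S$.

(i) Let $h_K$ be the projection of $u|_{V(K^\sharp)}$ onto the kernel of $\En(\cdot\,;K^\sharp)$, orthogonal with respect to $\|\cdot\|_{K^\sharp}$.
Since $V(K^\sharp)$ has at most $C|K|$ points, (G) gives
\begin{equation}\label{eq: projection}
\|u-h_K\|_{K^\sharp}^2\leq e^{a_1|K|}\,\En(u;K^\sharp).
\end{equation}

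We extend $h_K$ to a global floppy mode. Let $Y$ be a component of $\Z^d\setminus K$.
Every $z\in Y\cap K^{+1}$ is good, so $h_K$ is a rigid motion on $V(z^{+1})$ by \eqref{eq: good}.
By \eqref{eq: neighbors} and Lemma \ref{lemma: boundary} this rigid motion $\rho_Y$ does not depend on $z$.
With $Y_\infty$ the infinite component, define
\[
v_K=\begin{cases}h_K-\rho_{Y_\infty}&\text{on }V(K),\\ \rho_Y-\rho_{Y_\infty}&\text{on }V(Y),\text{ for each component }Y.\end{cases}
\]
Then $v_K$ is supported in $V(\hat K)$ and equals $h_K-\rho_{Y_\infty}$ on $V(K^{+1})$.
Every bond lies in $V(K^{+1})$ or in a single $V(Y)$. Hence $v_K$ is a floppy mode.

Set $\tilde u=u-\sum_Kv_K$. The sum is locally finite, and $\tilde u$ has the same strain as $u$ in every open bond.
For good $z$ we thus have $D_z(\tilde u)\leq C\En(u;z^{+\ell})$.
Now fix a cluster $K$. By \eqref{eq: one component}, every $v_{K'}$ with $K'\neq K$ is a rigid motion on $V(K^{+1})$, even if the two clusters are nested.
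Consequently $\tilde u$ differs from $u-h_K$ on $V(K^{+1})$ by a rigid motion, and \eqref{eq: projection} yields
\[
\sum_{z\in K}e^{-a_1t(z)}D_z(\tilde u)\leq Ce^{-a_1|K|}\|u-h_K\|^2_{K^\sharp}\leq C\,\En(u;K^\sharp).
\]
We sum over the good sites of $S$ and the clusters that meet $S$.

(ii) Let $\hat K$ be a hole and $\Gamma=Y_\infty\cap K^{+1}$. This set is connected, consists of at most $C|K|$ good sites, and meets no hole.
Fix $z_K\in\Gamma$. Using \eqref{eq: neighbors} and \eqref{eq: good} along paths in $\Gamma$ we obtain
\[
|u-\rho_{z_K}|^2\leq C|K|^4\,\En(u;K^\sharp)\qquad\text{on }V(\Gamma^{+1}).
\]
Define $\hat u=\rho_{z_K}$ on $V(\hat K)$ for every hole $\hat K$, and $\hat u=u$ elsewhere.
For $z\in\hat K\setminus K$ we have $D_z(\hat u)=0$. For $z\in K$ we compare $\hat u$ with $\rho_{z_K}$, and for $z$ outside the holes we compare it with $u$. In all cases
\[
D_z(\hat u)\leq C\,\En(u;z^{+\ell})+C\sum_{K:\,z\in K^{+1}}|K|^4\,\En(u;K^\sharp).
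\]
The claim follows because $\sum_{z\in K^{+1}}e^{-t(z)}|K|^4\leq C$.
\end{proof}

\section{Debye's law: Proof of Theorem \ref{theorem: Debye}}\label{sec: Debye}

By Lemma \ref{lemma: gap}, Theorem \ref{theorem: Debye} is a special case of the following result.

\begin{theorem}\label{theorem: Debye precise}
The conclusion of Theorem \ref{theorem: Debye} holds for every rigid network that satisfies {\rm (G)}, with $p_0=\max\{p(d),p(da_1)\}$.
\end{theorem}

\subsection{Korn's inequality and the homogenized coefficients}

Let $Q=[0,1)^d$, $Q'=[-1,2)^d$ and $Q''=[-2,3)^d$. For one of these cubes $O$ and a large integer $L$ we write
\[
O_L=LO\cap\Z^d,\qquad E_L(u;O)=L^{2-d}\,\En(u;O_L).
\]
To a displacement $u$ we attach a step function and a Lipschitz function,
\[
J_Lu(\xi)=(u_{x+\lfloor L\xi\rfloor})_{x\in V_0},\qquad I_Lu(\xi)=\sum_{z\in\Z^d}\chi(L\xi-z)\,\rho_z(L\xi),
\]
where $\chi(\xi)=\prod_i(1-|\xi_i|)_+$. A vector in $\R^d$ is identified with the constant element of $(\R^d)^{V_0}$.

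Let $\Omega_L$ be the event that $t\leq\sqrt L$ on $Q''_L$. By Lemma \ref{lemma: Peierls},
\begin{equation}\label{eq: Omega}
\Pb(\Omega_L^c)\leq C(p)L^de^{-\sqrt L},
\end{equation}
so almost surely $\Omega_L$ occurs for all large $L$.
We use the ergodic theorem in the following form. If $(f_z)$ is stationary and integrable, then almost surely $L^{-d}\sum_{z\in O_L}g(z/L)f_z\to\Ex f_0\int_Og$ for all continuous $g$, and the convergence also holds in $L^1(\Pb)$.
In particular, for $p\geq p(d\alpha)$ the quantities
\[
W_L(\alpha)=L^{-d}\sum_{z\in Q''_L}e^{d\alpha t(z)}\geq1
\]
converge to a constant, almost surely and in $L^1(\Pb)$.
As is usual for degenerate coefficients, see e.g.~\cite{NeScSc}, we remove the weights by lowering the exponent.

\begin{lemma}\label{lemma: Korn}
Let $q=\frac{2d}{d+1}$, and let $(w,\alpha)=(\hat u,1)$ or, if {\rm (G)} holds, $(w,\alpha)=(\tilde u,a_1)$. For large $L$ we have on $\Omega_L$
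\[
\|e(I_Lw)\|^2_{L^q(Q')}+L\,\|I_Lw-J_Lw\|^2_{L^2(Q')}\leq C\,W_L(\alpha)^{1/d}E_L(u;Q'').
\]
\end{lemma}

\begin{proof}
By \eqref{eq: neighbors}, on the cube $(z+[0,1)^d)/L$ we have
\[
L^{-2}|e(I_Lw)|^2+|I_Lw-J_Lw|^2\leq C\sum_{z'\in z^{+1}}D_{z'}(w).
\]
Since $q<2$ and $2-2d/q=1-d$, the left-hand side of the claim is at most
\[
CL^{1-d}\Big(\sum_{z\in S}D_z(w)^{q/2}\Big)^{2/q}\leq CL^{1-d}\Big(\sum_{z\in S}e^{d\alpha t(z)}\Big)^{1/d}\sum_{z\in S}e^{-\alpha t(z)}D_z(w),
\]
where $S=(Q'_L)^{+1}$ and we used H\"older's inequality.
On $\Omega_L$ we have $S^*\subseteq Q''_L$, and Theorem \ref{theorem: approximation precise} applies.
\end{proof}

Note that $q>1$ and $q>\frac{2d}{d+2}$. Thus Korn's inequality holds in $W^{1,q}$ of a cube, and this space embeds compactly into $L^2$.

For a displacement $u$ we define $\Pi u$ hole by hole as the orthogonal projection onto the floppy modes supported in that hole, and as zero outside the holes.
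On square-summable displacements $\Pi$ is an orthogonal projection onto a subspace of $\ker H$.
Regarding $v\in\R^d$ as a constant displacement, we define the effective mass as the symmetric matrix $\M$ with
\begin{equation}\label{eq: M}
\langle\M v,v\rangle=\Ex\,\|(1-\Pi)v\|_{\{0\}}^2 .
\end{equation}
It is finite because the integrand is at most $C(1+t(0))^d|v|^2$. It is positive definite because $\Pb(t(0)=0)>0$.

Parts (ii) and (iv) of the next lemma are the usual corrector and duality arguments of stochastic homogenization, cf.~\cite{JiKoOl}.

\begin{lemma}\label{lemma: homogenization}
Let $p\geq p(d)$. Almost surely the following hold.
\begin{itemize}
\item[(i)] If $J_Lu_L\to U$ in $L^2(Q')$, then $L^{-d}\|(1-\Pi)u_L\|^2_{Q_L}\to\int_Q\langle\M U,U\rangle$.
\item[(ii)] For every rational $\eta>0$ there are linear maps $U\mapsto u_L$ on $C^\infty(\R^d;\R^d)$ such that $u_L$ is supported in $L\operatorname{supp}U$, $J_Lu_L\to U$ locally uniformly, and
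\[
\lim_{L\to\infty}E_L(u_L;Q'')\leq\int_{Q''}\A(e(U))+\eta|e(U)|^2 .
\]
\item[(iii)] The form $\A$ is positive definite.
\item[(iv)] If $J_Lu_L\to U$ in $L^2(Q)$ and $E_L(u_L;Q)\leq\Lambda$, then $U\in H^1(Q)$ and $\int_Q\A(e(U))\leq\Lambda$.
\end{itemize}
In {\rm (i)} and {\rm (iv)}, $U$ is $\R^d$-valued and $L$ may run through a subsequence.
\end{lemma}

\begin{proof}
(i) On $\Omega_L$ the holes that meet $Q_L$ lie in $Q'_L$, and so
\begin{equation}\label{eq: contraction}
L^{-d}\|(1-\Pi)u\|^2_{Q_L}\leq C\|J_Lu\|^2_{L^2(Q')}.
\end{equation}
By density we may therefore assume that $(u_L)_x=U(x/L)$ with $U$ smooth.
Let $\psi_x$ be the matrix $v\mapsto((1-\Pi)v)_x$.
Since $u_L$ oscillates by $O(L^{-1/2})$ on each of these holes, $(1-\Pi)u_L$ differs from $x\mapsto\psi_xU(x/L)$ by $O(L^{(d-1)/2})$ in the norm $\|\cdot\|_{Q_L}$.
The field $\psi$ is stationary and square-integrable, and the ergodic theorem gives the claim.

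(ii) Consider the square-integrable stationary fields on the bonds that vanish on closed bonds, with the scalar product $\Ex\sum_{b\in B_0}\kappa_b\sigma_b\sigma'_b$.
Let $\sigma^F$ be the component of $(\omega_b\eps_b(F))_b$ orthogonal to all fields $(\omega_b\eps_b(\varphi))_b$ with $\varphi$ bounded and stationary.
Then $\sigma^F$ is linear in $F$, and its squared norm is $\A(F)$.
Approximating on a basis, we find bounded stationary displacements $\varphi^F$, linear in $F$, whose energy in \eqref{eq: A} is at most $\A(F)+\eta|F|^2$. Set
\[
(u_L)_x=U(x/L)+L^{-1}\varphi_x^{e(U)(x/L)}.
\]
For $b=\{x,y\}$ and $F=e(U)(x/L)$ we have $\eps_b(u_L)=L^{-1}\eps_b(F+\varphi^F)+O(L^{-2})$, and the ergodic theorem applies again.

(iii) We apply (ii) to $U(\xi)=F\xi$. By Lemma \ref{lemma: Korn} and Korn's inequality there are rigid motions $r_L$ with
\[
\limsup_{L\to\infty}\|J_L\hat u_L-r_L\|^2_{L^2(Q)}\leq C(p)\big(\A(F)+\eta|F|^2\big).
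\]
On the set $G_L=\{\xi\in Q:t(\lfloor L\xi\rfloor)=0\}$ we have $J_L\hat u_L=J_Lu_L=U+o(1)$.
By the ergodic theorem $\int_{G_L}|f|^2\geq c(p)\int_Q|f|^2$ for large $L$ and all affine $f$.
Taking $f=U-r_L$ and letting $\eta\to0$ we obtain $\A(F)\geq c(p)|F|^2$.

(iv) By stationarity, the orthogonality which defines $\sigma^F$ means that
\begin{equation}\label{eq: equilibrium}
\sum_{y:\,b=\{x,y\}}\kappa_b\sigma_b^F\,(x-y)=0\qquad\text{for every }x\in V .
\end{equation}
It also gives $\Ex\sum_{b\in B_0}\kappa_b\sigma^F_b\eps_b(F')=\A(F,F')$, the bilinear form of $\A$.
Let $\Phi$ be a smooth field of symmetric matrices with compact support in the interior of $Q$. With $x_b$ the midpoint of $b$, put
\[
\zeta_b=L^{-1}\sigma_b^{\Phi(x_b/L)},\qquad T_L(u)=L^{2-d}\sum_b\kappa_b\zeta_b\eps_b(u).
\]
Since $\zeta$ vanishes on closed bonds,
\begin{equation}\label{eq: duality}
E_L(u_L;Q)\geq2T_L(u_L)-L^{2-d}\sum_b\kappa_b\zeta_b^2,
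\end{equation}
and the last term converges to $\int_Q\A(\Phi)$.
Summation by parts and \eqref{eq: equilibrium} with $F=\Phi(x/L)$ give $T_L(u)=L^{-d}\sum_x\langle u_x,f_x\rangle$, where $f$ is supported in $V(Q_L)$ and
\[
|f_x|\leq C(\Phi)\sum_{b\ni x}\max_{|F|=1}|\sigma_b^F| .
\]
By the ergodic theorem, $|T_L(u)|\leq C(\Phi,p)\|J_Lu\|_{L^2(Q)}$ for large $L$.
For smooth $U'$ we have $T_L(U'(\cdot/L))\to\int_Q\A(\Phi,e(U'))$.
By density, $T_L(u_L)$ converges to the distributional pairing $\int_Q\A(\Phi,e(U))$.
We pass to the limit in \eqref{eq: duality} and take the supremum over $\Phi$. By (iii) this gives $e(U)\in L^2(Q)$ and $\int_Q\A(e(U))\leq\Lambda$.
Korn's inequality then shows $U\in H^1(Q)$.
\end{proof}

\subsection{Counting modes and the proof of Theorem \ref{theorem: Debye precise}}

Consider the eigenvalues of $\int_Q\A(e(U))$ relative to $\int_Q\langle\M U,U\rangle$.
Let $n^-(\Lambda)$ be the number of those below $\Lambda$ on $H^1_0(Q;\R^d)$, and $n^+(\Lambda)$ the number of those not exceeding $\Lambda$ on $H^1(Q;\R^d)$.
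Weyl's law for coercive elliptic systems, see \cite{BiSo,Metivier}, states that
\begin{equation}\label{eq: Weyl}
\lim_{\Lambda\to\infty}\Lambda^{-d/2}n^\pm(\Lambda)=c_D .
\end{equation}

A box of side $L$ carries a bounded number of sound waves with $\lambda\leq\Lambda L^{-2}$, whereas cutting the bonds along its boundary may create of order $L^{d-1}$ floppy modes.
For this reason we compare dimensions in infinite volume.
For a bounded random operator $T$ that is covariant under $L\Z^d$, set
\[
\tau(T)=L^{-d}\,\Ex\tr\big(\1_{V(Q_L)}T\1_{V(Q_L)}\big).
\]
If $P,P'$ are covariant orthogonal projections, we have the standard implication
\begin{equation}\label{eq: dimension}
T\text{ maps }\ran P\text{ injectively into }\ran P'\quad\Longrightarrow\quad\tau(P)\leq\tau(P').
\end{equation}
Indeed, the polar decomposition of $TP$ gives a covariant partial isometry $R$ with $R^*R=P$ and $RR^*\leq P'$, and $\tau(R^*R)=\tau(RR^*)$ by translation invariance.

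\begin{proof}[Proof of Theorem \ref{theorem: Debye precise}]
Let $P_\lambda=\1_{[0,\lambda]}(H)-\Pi$, which is an orthogonal projection. We show that
\begin{equation}\label{eq: goal}
\lim_{\lambda\searrow0}\lambda^{-d/2}\tau(P_\lambda)=c_D .
\end{equation}
Since $P_0\leq P_\lambda$, this implies $\tau(P_0)=0$. Hence $\tau(P_\lambda)=N(\lambda)-N(0)$, and the theorem follows.

\smallskip
\emph{Lower bound.}
Fix $\Lambda>0$. There is a space $X$ of smooth maps with compact support in the interior of $Q$, of dimension $n^-(\Lambda)$, such that $\int_Q\A(e(U))<\Lambda\int_Q\langle\M U,U\rangle$ on $X\setminus\{0\}$.
With $u_L$ from Lemma \ref{lemma: homogenization} (ii) and $\eta$ small, let $X_L=\{(1-\Pi)u_L:U\in X\}$.
The map $1-\Pi$ does not change the energy, and on $\Omega_L$ it enlarges these supports by at most $\sqrt L$.
By Lemma \ref{lemma: homogenization} (i) and (ii), with probability tending to one the space $X_L$ has dimension $n^-(\Lambda)$, its elements are supported in cells of $Q_L$ at distance at least $2$ from $\Z^d\setminus Q_L$, and they satisfy $\En(u)\leq\Lambda L^{-2}\|u\|^2$.

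We do the same in every box $y+Q_L$, $y\in L\Z^d$, keep the boxes in which these properties hold, and let $P$ project onto the orthogonal sum of their spaces.
No bond meets two of the supports. Thus every $u\in\ran P$ satisfies $\Pi u=0$ and $\En(u)\leq\Lambda L^{-2}\|u\|^2$.
If $\lambda\geq\Lambda L^{-2}$, it follows that $P_\lambda$ is injective on $\ran P$.
We take the least such $L$. Then \eqref{eq: dimension} gives $\tau(P_\lambda)\geq(1-o(1))L^{-d}n^-(\Lambda)$, that is,
\begin{equation}\label{eq: lower}
\liminf_{\lambda\searrow0}\lambda^{-d/2}\tau(P_\lambda)\geq\Lambda^{-d/2}n^-(\Lambda).
\end{equation}

\smallskip
\emph{A local inequality.}
Fix $\Lambda,\delta>0$. We call a finite family of linear functionals of $u|_{V(Q''_L)}$ \emph{admissible} if
\begin{equation}\label{eq: local}
\Lambda L^{-d}\|u\|^2_{Q_L}\leq E_L(u;Q)+\delta E_L(u;Q'')
\end{equation}
for all $u$ with $\Pi u=0$ on which the functionals vanish. For such $u$ we have $u=(1-\Pi)\tilde u$.
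On $\Omega_L$ the restriction of $I_L\tilde u$ to $Q'$ depends only on $u|_{V(Q''_L)}$. We consider three families.

(a) The coordinates of $u$ on $V(Q_L)$ are always admissible. There are $CL^d$ of them.

(b) On $\Omega_L$, divide $Q'$ into cubes of side $1/j$ and require that $I_L\tilde u$ be $L^2$-orthogonal to the rigid motions on each of them. These are $Cj^d$ conditions.
On each cube the Korn and Sobolev inequalities give $\|I_L\tilde u\|_{L^2}^2\leq Cj^{-1}\|e(I_L\tilde u)\|^2_{L^q}$.
We sum over the cubes, using $q<2$. Then \eqref{eq: contraction} and Lemma \ref{lemma: Korn} yield
\[
L^{-d}\|u\|^2_{Q_L}\leq C_1\Big(\frac1j+\frac1L\Big)W_L(a_1)^{1/d}E_L(u;Q'').
\]
Let $j=\lceil2C_1\Lambda\delta^{-1}W_L(a_1)^{1/d}\rceil$. If $j\leq L$, the family is admissible, and otherwise we use (a).
In both cases we have on $\Omega_L$ an admissible family with at most $C(\Lambda,\delta)W_L(a_1)$ members.

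(c) On $\Omega_L$, take the functionals $u\mapsto\int_Q\langle\M I_L\tilde u,\Psi_i\rangle$, where $\Psi_1,\dots,\Psi_{n^+(\Lambda)}$ are the eigenfunctions counted by $n^+(\Lambda)$.
We claim that almost surely this family is admissible for all large $L$.
Otherwise, along a subsequence, there are $u_L$ in the kernel of the functionals with
\[
\Pi u_L=0,\qquad L^{-d}\|u_L\|^2_{Q_L}=1,\qquad E_L(u_L;Q)+\delta E_L(u_L;Q'')<\Lambda .
\]
By Lemma \ref{lemma: Korn} and Korn's inequality there are rigid motions $r_L$ such that $I_L\tilde u_L-r_L$ is bounded in $W^{1,q}(Q')$. Moreover, $I_L\tilde u_L-J_L\tilde u_L\to0$ in $L^2(Q')$.
The $r_L$ are bounded. Indeed, Lemma \ref{lemma: homogenization} (i) holds uniformly on the unit sphere of the rigid motions, and with \eqref{eq: contraction} it gives, for large $L$,
\[
c(p)\|r_L\|_{L^2(Q')}\leq L^{-d/2}\|(1-\Pi)r_L(\cdot/L)\|_{Q_L}\leq1+C\|J_L\tilde u_L-r_L\|_{L^2(Q')}+\frac CL\|r_L\|_{L^2(Q')}.
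\]
Along a further subsequence, $I_L\tilde u_L$ and $J_L\tilde u_L$ therefore converge in $L^2(Q')$ to some $U$.
Since $\tilde u_L$ has the same energy as $u_L$, Lemma \ref{lemma: homogenization} (i) and (iv) give
\[
U\in H^1(Q),\qquad\int_Q\langle\M U,U\rangle=1,\qquad\int_Q\A(e(U))\leq\Lambda .
\]
But $U$ is orthogonal to all $\Psi_i$, which forces $\int_Q\A(e(U))>\Lambda$. This proves the claim.

We choose the smallest admissible one of the three families and call its size $n_L$.
By (b), (c), \eqref{eq: Omega} and the uniform integrability of $W_L(a_1)$,
\begin{equation}\label{eq: number}
\limsup_{L\to\infty}\Ex\,n_L\leq n^+(\Lambda).
\end{equation}

\smallskip
\emph{Upper bound.}
We make this choice in every box $y+Q_L$, $y\in L\Z^d$, and normalize the functionals.
Let $T$ be the operator that writes their values into the first $n_L$ coordinates of the respective box, with respect to a fixed orthonormal basis.
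It is bounded and covariant, and its range lies in that of a projection $P'$ with $\tau(P')=L^{-d}\Ex\,n_L$.
If $u\in\ran P_\lambda$ and $Tu=0$, we sum \eqref{eq: local} over all boxes and find
\[
\Lambda\|u\|^2\leq(1+5^d\delta)L^2\En(u)\leq(1+5^d\delta)L^2\lambda\|u\|^2 .
\]
Let $L$ be the largest integer with $(1+5^d\delta)L^2\lambda<\Lambda$. Then $u=0$, so \eqref{eq: dimension} and \eqref{eq: number} give
\begin{equation}\label{eq: upper}
\limsup_{\lambda\searrow0}\lambda^{-d/2}\tau(P_\lambda)\leq(1+5^d\delta)^{d/2}\Lambda^{-d/2}n^+(\Lambda).
\end{equation}
Letting $\delta\to0$ and $\Lambda\to\infty$ in \eqref{eq: lower} and \eqref{eq: upper}, we obtain \eqref{eq: goal} from \eqref{eq: Weyl}.
\end{proof}

\section{Chains of levers: Proof of Theorems \ref{theorem: failure} and \ref{theorem: power law}}\label{sec: levers}

Both lower bounds come from finite pieces of the network that are rigid but very soft.
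Linkages with geometrically decaying motion are familiar in mechanics, see e.g.~\cite{KaLu}.

\begin{lemma}\label{lemma: soft}
Let all degrees in the network be at most $k$. Let $\mathcal G$ be a finite connected subnetwork with $n$ vertices whose only strain-free displacements are rigid motions.
Suppose that some displacement of $\mathcal G$ has energy $E$ and distance at least $c_0>0$ from the rigid motions in the norm $\|\cdot\|$. Then
\[
N(\lambda)-N(0)\geq\big(p(1-p)\big)^{kn}\qquad\text{for all }\lambda\geq E/c_0^2 .
\]
\end{lemma}

\begin{proof}
By the min-max principle, $\mathcal G$ has an eigenvalue in $(0,E/c_0^2]$.
The event that $\mathcal G$ is a connected component of the graph of open bonds prescribes the state of at most $kn$ bonds.
Each translate of $\mathcal G$ for which this event occurs carries an eigenvector of $H$ with that eigenvalue, and the supports are disjoint.
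The projection onto their span has trace per cell equal to the probability of the event.
\end{proof}

In both constructions below, the displacement vanishes at two vertices of a rigid \emph{ground} and rotates a unit bond elsewhere with angular velocity $1$.
The two ground vertices can be taken at distance $1$, so the distance from the rigid motions is at least a constant $c_0$ that depends only on the masses.
We also use that a rectangle with integer corners, together with all vertices and bonds inside it, is rigid, since it is triangulated.

\begin{proof}[Proof of Theorem \ref{theorem: failure}]
Lemma \ref{lemma: local rigidity} holds with $\ell=2$ for every $\theta$, because the triangulated square $[-2,2]^2$ contains $V(0^{+1})$.
Hence $p(2)$ does not depend on $\theta$, and (i) follows from Lemma \ref{lemma: homogenization} (iii).

Fix integers $0<r<s$ and $n\geq1$, and let $x_i=i(s+2)$ and $y_i=x_i-(s-r)-1$ for $i=0,\dots,n$. Note that $y_{i+1}=x_i+r+1$.
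The subnetwork $\mathcal G$ consists of the ground $[y_0,x_n+r]\times[-1,0]$, the bodies $[y_i,x_i+r]\times[1,2]$, and the following connections:
\begin{itemize}
\item[(a)] for $0\leq i\leq n$, the bond from $(x_i,0)$ to $(x_i,1)$;
\item[(b)] for $0\leq i\leq n$, the vertex $(y_i+\theta,\frac12)$, joined to $(y_i,0)$, $(y_i+1,0)$ and $(y_i+1,1)$;
\item[(c)] for $0\leq i<n$, the vertex $(x_i+r+\theta,\frac12)$, joined to $(x_i+r,0)$, $(x_i+r,1)$ and $(y_{i+1},1)$;
\item[(d)] the bond from $(x_n+1,0)$ to $(x_n+1,1)$.
\end{itemize}
It has at most $14s(n+1)$ vertices.

We determine the displacements that vanish on the ground and have zero strain in all bonds except (d).
Body $i$ moves rigidly, with displacement $(\alpha_i,\beta_i+\gamma_i\xi)$ at the point $(x_i+\xi,1)$.
Condition (a) says that $\beta_i=0$. The vertex in (b) is held at rest by its two lower bonds, and its third bond gives
\[
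(1-\theta)\alpha_i=\tfrac12(s-r)\gamma_i .
\]
If $(w_1,w_2)$ is the displacement of the vertex in (c), its three bonds give
\begin{align*}
\theta w_1+\tfrac12w_2&=0,\\
-\theta w_1+\tfrac12w_2&=-\theta\alpha_i+\tfrac12r\gamma_i=\frac{r-s\theta}{2(1-\theta)}\,\gamma_i,\\
(1-\theta)w_1+\tfrac12w_2&=(1-\theta)\alpha_{i+1}-\tfrac12(s-r+1)\gamma_{i+1}=-\tfrac12\gamma_{i+1}.
\end{align*}
The first two equations determine $w$, and the third becomes
\[
\gamma_{i+1}=\mu\gamma_i,\qquad\mu=\mu_{r,s}(\theta)=\frac{(s\theta-r)(2\theta-1)}{2\theta(1-\theta)} .
\]
The strain in the bond (d) is $\gamma_n=\mu^n\gamma_0$.

Suppose that $0<|\mu|<1$. Then $\mathcal G$ is rigid, and the displacement with $\gamma_0=1$ has energy $\mu^{2n}$.
Lemma \ref{lemma: soft} with $k=8$ gives
\[
N(\lambda)-N(0)\geq\big(p(1-p)\big)^{112s(n+1)}\qquad\text{for }\lambda\geq\mu^{2n}/c_0^2 .
\]
For each $\lambda$ we take the least admissible $n$ and obtain
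\begin{equation}\label{eq: exponent}
\limsup_{\lambda\searrow0}\frac{\log(N(\lambda)-N(0))}{\log\lambda}\leq\frac{56\,s\,\log(p(1-p))}{\log|\mu_{r,s}(\theta)|}.
\end{equation}

Consider the set of $\theta$ such that, for some $r$ and $s$, we have $0<|\mu_{r,s}(\theta)|<1$ and the right-hand side of \eqref{eq: exponent} is less than $\gamma$.
This set is open and contains a punctured neighborhood of every rational number in $(0,1)$. This proves (ii).
For $\theta$ as in (iii), let $r$ be the integer nearest to $s\theta$. Along a subsequence the right-hand side of \eqref{eq: exponent} tends to $0$, for every $p\in(0,1)$. Since $N$ is bounded, (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: power law}]
In our coordinates $V=\Z^2$, and the bonds have the directions $(1,0)$, $(0,1)$ and $(1,1)$.
We take the ground $[0,3n+2]\times[-1,0]$ and the bodies $[3i,3i+2]\times[1,2]$, $i=0,\dots,n$, and join $(3i,0)$ to $(3i,1)$ and to $(3i+1,1)$.
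If the ground is at rest, body $i$ can only rotate about $(3i,0)$, with some angular velocity $\gamma_i$.
For $i<n$ we add the bond from $(3i+2,1)$ to $(3i+3,2)$, whose strain is $-\gamma_i-2\gamma_{i+1}$.
Finally we add the bond from $(3n+1,0)$ to $(3n+1,1)$, whose strain is $\gamma_n$.
This subnetwork is rigid and has $12(n+1)$ vertices. The displacement with $\gamma_i=(-\frac12)^i$ has energy $C4^{-n}$.
The lower bound now follows from Lemma \ref{lemma: soft}.

Below the critical probability, the open component $\mathcal C$ of the origin satisfies $\Pb(|\mathcal C|\geq n)\leq Ce^{-c(p)n}$, see \cite{AnVe}.
The operator $H$ is the direct sum of its restrictions to the open components.
By Lemma \ref{lemma: gap}, a component with an eigenvalue in $(0,\lambda]$ has at least $a^{-1}\log(1/\lambda)$ vertices. Hence
\[
N(\lambda)-N(0)\leq2\,\Pb\big(|\mathcal C|\geq a^{-1}\log(1/\lambda)\big)\leq C\lambda^{c(p)/a}. \qedhere
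\]
\end{proof}

\begin{rem}
The last construction shows that the exponential rate in Lemma \ref{lemma: gap} is optimal up to the value of $a$, even for the triangular lattice.
\end{rem}

\begin{rem}
Two questions are not decided here. We do not know whether Debye's law holds on the triangular lattice for all $p$ at which $\A$ is positive definite. By Theorem \ref{theorem: failure}, the corresponding statement is false for some rational geometries.
We also do not know whether the conclusion of Theorem \ref{theorem: Debye} holds for $\mathcal N_\theta$ for Lebesgue almost every $\theta$.
\end{rem}

\end{document}
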